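\documentclass[12pt]{amsart}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{addendum}[thm]{Addendum}
\theoremstyle{definition}
\newtheorem{notations}[thm]{Notations}
\newtheorem{remark}[thm]{Remark}
\newtheorem{definition}[thm]{Definition}
\newtheorem{claim}[thm]{Claim}
\newtheorem{assumption}[thm]{Assumption}
\numberwithin{equation}{section}
\newcommand{\C}{{\mathbb C}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\sE}{{\mathcal E}}
\newcommand{\sL}{{\mathcal L}}
\newcommand{\sP}{{\mathcal P}}
\newcommand{\sX}{{\mathcal X}}
\newcommand{\db}{\bar\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\dv}{{\rm div}}
\newcommand{\re}{{\rm Re}\,}
\newcommand{\tr}[1]{\langle #1\rangle}
\begin{document}
\title[On the rigidity problem]{On the rigidity problem for surfaces of
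general type over function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

Fix a complex projective curve $B$ and a finite subset $S$, and write
$B_0=B-S$. By the theorem of Parshin and Arakelov \cite{A}, $B_0$ carries
only finitely many non-isotrivial smooth families of curves of a given
genus $\geq 2$. For fibres of higher dimension, Bedulev and Viehweg
\cite{BV} replaced this statement by two problems:
\begin{quote}
(B) Do the families with a given Hilbert polynomial form a bounded set?
\end{quote}
\begin{quote}
(R) Which of them can be deformed, with $B_0$ kept fixed?
\end{quote}
They solved (B) for surfaces of general type and left (R) open. Kov\'acs
and Lieblich \cite{KL} later solved (B) for all canonically polarized
manifolds, over bases of any dimension.

For abelian varieties and K3 surfaces the Torelli theorem reduces (R) to
Hodge theory, and the answer is due to Faltings \cite{F}, Saito \cite{Sa}
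and Saito--Zucker \cite{SZ}. For fibres of general type one has sufficient
conditions for rigidity. They cover families with non-zero
Griffiths--Yukawa coupling (Viehweg--Zuo \cite{VZ2}, Kov\'acs \cite{K}),
certain towers of curves (Patakfalvi \cite{P}), and families in general
position in a moduli space with generically finite period map
(Chen--Hu--Sun--Zuo \cite{CHSZ}, Engel--Lin--Tayou \cite{ELT}). The obvious
non-rigid families are products with a constant factor and their quotients.
Zuo \cite[7.3.1]{Z} conjectured that, up to a dominant map, there are no
others.

In this article we prove a structure theorem for all non-rigid families of
minimal surfaces of general type:
\begin{quote}
If a non-isotrivial family over $B_0$ moves, then either the general fibre
of the deformation is birational to a quotient of a product of curves, or
the deformation has only one effective parameter and is of K3 type.
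\end{quote}
``K3 type'' means that the square root of a bicanonical form generates a
variation of Hodge structures with Hodge numbers $(1,2,1)$, as the
$2$-form does for the families of Saito and Zucker. No Torelli theorem is
assumed, and $p_g=0$ is allowed. Together with (B), this gives Shafarevich's
finiteness statement outside of these two classes. For families of variation
at least two, the quotients of products are the only exception
(see \ref{fin1} and \ref{fin2}).

We do not classify the families of K3 type. In the first alternative we
describe the fibres, not the total space. The method is restricted to
fibres of dimension two.

The proof uses an analogue, for surfaces, of the Teichm\"uller norm. For
curves, Teichm\"uller theory was applied to Shafarevich's conjecture by
Imayoshi and Shiga \cite{IS}. We show that the norm of the direction of
deformation is constant along $B_0$, and deduce that it is attained by a
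bicanonical form. Two independent such forms define an isotrivial pencil,
and a unique one generates the variation of K3 type. Hodge bundles of cyclic
coverings were introduced into the subject by Viehweg and Zuo \cite{VZ1}.
Horizontal lifts and $L^2$ estimates are used as by Schumacher \cite{Sch}
and Berndtsson \cite{Be}, and the passage from a weight to a bicanonical
form is suggested by the work of Berndtsson and P\u aun \cite{BP}.

\section{Non-rigid families of surfaces of general type}

All varieties are defined over $\C$. A non-trivial one-parameter deformation
of a non-isotrivial family leads to the following situation.

\begin{assumption}\label{ass}
$B_0$ and $T$ are non-singular connected quasi-projective curves, and
$f:X\to B_0\times T$ is a smooth projective morphism whose fibres are
minimal surfaces of general type. For general $t$ and $b$, the restrictions
of $f$ to $B_0\times\{t\}$ and to $\{b\}\times T$ are non-isotrivial.
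\end{assumption}

\begin{definition}\label{types}\
\begin{enumerate}
\item[a)] A surface is a \emph{product-quotient} if it is birational to
$(C\times C')/G$, for curves $C$, $C'$ and a finite group $G$ acting
diagonally.
\item[b)] The family $f$ is \emph{of K3 type} if, over some Zariski open
dense subset of $B_0\times T$, there is a section $\sigma$ of
$f_*\omega^2_{X/B_0\times T}$ with the following properties. The
desingularized double coverings defined by $\sqrt\sigma$ form a smooth
family. In their second cohomology, $\sqrt\sigma$ spans the $(2,0)$-part of
a real subvariation of Hodge structures with Hodge numbers $(1,2,1)$. The
period map of this subvariation, with values in a product of two upper half
planes, is locally of the form $(\tau_1(b),\tau_2(t))$ with non-constant
$\tau_1$ and $\tau_2$.
\end{enumerate}
\end{definition}

A surface birational to an isotrivial fibration in curves of genus $\geq2$
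is a product-quotient (see \cite{Se}). In any family the product-quotients
lie over a countable union of constructible sets. So either the general
fibre is one, or the very general fibre is not.

\begin{thm}\label{main}
Under the assumption \ref{ass} at least one of the following holds.
\begin{enumerate}
\item[a)] The general fibre of $f$ is a product-quotient.
\item[b)] The family $f$ is of K3 type.
\end{enumerate}
\end{thm}

The variation of a family is the dimension of its image in the moduli
scheme.

\begin{addendum}\label{add}
Let $Z_1$ and $Z_2$ be non-singular connected quasi-projective varieties.
Consider a smooth projective family of minimal surfaces of general type over
$Z_1\times Z_2$, whose restrictions to general slices $Z_1\times\{t\}$ and
$\{b\}\times Z_2$ have variations $v_1\geq1$ and $v_2\geq 1$. If the general
fibre is not a product-quotient, then $v_1=v_2=1$. Moreover the kernel of the
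Kodaira--Spencer map on $T_tZ_2$, at a general point $(b,t)$, does not
depend on $b$.
\end{addendum}

\begin{remark}
The surfaces $P_b(x_0,x_1)+Q_t(x_2,x_3)=0$ in ${\mathbb P}^3$ (see
\cite{VZ3}, \cite{Z}) are examples for a). Both alternatives hold for
$C_b\times C'_t$, if the two families of curves cover non-isotrivial
families of elliptic curves.
\end{remark}

\begin{notations}\label{not}
We choose a Zariski open dense subset $U\subset B_0\times T$ over which the
relative canonical model $\sX\to U$ is a product, locally on $\sX$ in the
analytic topology. A fibre $F$ of $\sX$ is regarded as a compact orbifold
with ample canonical bundle $K$. Tensors, charts and desingularizations are
meant in the orbifold sense.

We write $b,t$ for local coordinates on the two factors, and
$\xi=\partial/\partial b$, $\eta=\partial/\partial t$. Shrinking $U$, we
assume that their Kodaira--Spencer classes in $H^1(F,T_F)$ vanish nowhere.
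Since \ref{ass} is symmetric, all results hold with $\xi$ and $\eta$
interchanged.
\end{notations}

\section{Volume forms and the Teichm\"uller norm}

Fix a fibre $F$. A \emph{lift} of $\eta$ is a smooth $(1,0)$ vector field
$v=\partial_t+v^i\partial_i$ along $F$ which projects to $\eta$. The tensor
$A=\db v$ represents the Kodaira--Spencer class. It defines a real function
$$\tr A=\sum A^i_{\bar k}\,\overline{A^k_{\bar\imath}}$$
on $F$, which involves no metric and may be negative. The contraction
$A\omega$ with a local $(2,0)$-form $\omega$ is a $(1,1)$-form, and
\begin{equation}\label{wedge}
A\omega\wedge\overline{A\omega}=-\tr A\,\omega\wedge\bar\omega .
\end{equation}
If $A$ is symmetric for a K\"ahler metric, then $A\omega$ is primitive and
$\tr A=|A|^2$. Let $A'$ represent the class of $\xi$. The mixed
Griffiths--Yukawa coupling is the linear form
$$Y(\sigma)=\int_F A\sqrt\sigma\wedge A'\sqrt\sigma
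\qquad\mbox{on }H^0(F,2K).$$
It is the cup product of the two classes in $H^2(F,-K)$.

Let $\sP$ be the set of non-zero measures on $F$ which are locally of the
form $\mu=e^\varphi dz^1dz^2d\bar z^1d\bar z^2$ with $\varphi$
plurisubharmonic, and let $\|\mu\|$ be the total mass. We call $\mu$
\emph{regular} if $\varphi$ is smooth and strictly plurisubharmonic. We use
the following standard facts.
\begin{itemize}
\item $\sP$ is stable under $\max(\mu,\mu')$ and $(\mu^p+\mu'^p)^{1/p}$.
\item Each $\mu\in\sP$ is a decreasing limit of regular ones (use
\cite{CGZ} and add a small regular form).
\item The elements of mass one have uniformly bounded densities and form a
compact set for the $L^1$ topology. This remains true if $F$ varies over a
compact subset of $U$.
\end{itemize}
A section $0\neq s\in H^0(F,\nu K)$ defines $|s|^{2/\nu}\in\sP$. For a
bicanonical form we write $\|\sigma\|=\int|\sigma|$, and $\|Y\|$ denotes the
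dual norm of $Y$.

\begin{definition}\label{norm}
For $\mu\in\sP$ put
$$N_\eta(\mu)=\inf_v\int_F\tr{\db v}\,\mu,\qquad
\lambda_\eta^2=\max_{\mu\in\sP}\frac{N_\eta(\mu)}{\|\mu\|}.$$
We call $\mu$ \emph{extremal} if it attains the maximum. On the space of
those $\sigma\in H^0(F,2K)$ for which $\int|\sigma|^2/\mu<\infty$, write
$$Y(\sigma)=\int\sigma\bar\tau_\mu/\mu,\qquad\mbox{and put}\qquad
W(\mu)=Y(\tau_\mu)=\int|\tau_\mu|^2/\mu .$$
\end{definition}

As an infimum of continuous functions, $N_\eta$ is upper semicontinuous in
$(F,\mu)$, so the maximum exists. $W$ is upper semicontinuous by Fatou's
lemma, and $W(\mu)\leq\|Y\|^2\|\mu\|$ by the Cauchy--Schwarz inequality.

Suppose that $\varphi$ is smooth and has been extended to the neighboring
fibres. Put
$$\kappa(v)=v(\varphi)+\partial_iv^i,\qquad
\sE(v)=|\kappa(v)|^2+\varphi_{v\bar v},$$
where $\varphi_{v\bar v}$ is the Levi form. For a vector field $u$ on $F$
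write $\dv_\mu u=u(\varphi)+\partial_iu^i$. The Lie derivative of $\mu$ along
$v$ is $\kappa(v)\mu$, and
$$\bar v(\kappa(v))=\varphi_{v\bar v}-\tr{\db v}
+\dv_\mu\bigl(\bar v(v^i)\partial_i\bigr).$$
Hence, for every lift $v$,
\begin{equation}\label{second}
\partial_t\partial_{\bar t}\|\mu\|=\int_F\bigl(\sE(v)-\tr{\db v}\bigr)\mu .
\end{equation}
In a chart, two integrations by parts give
\begin{equation}\label{parts}
\int\tr{\db u}\rho=\int\Bigl(|\partial_iu^i|^2\rho
+2\re\bigl(\overline{\partial_iu^i}\,u(\rho)\bigr)+\rho_{u\bar u}\Bigr),
\end{equation}
whenever $u$ or the real function $\rho$ has compact support. For
$\rho=e^\varphi$ the right hand side is
$$q_\mu(u)=\int\bigl(|\dv_\mu u|^2+\varphi_{u\bar u}\bigr)\mu .$$

\begin{lemma}\label{regular}
Let $\mu$ be regular. There are an extension of $\varphi$ and a lift
$v_\mu$, such that $\kappa(v_\mu)=0$ and such that $v_\mu$ lies in the kernel
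of the Levi form along $F$. The tensor $A_\mu=\db v_\mu$ is symmetric for
$i\partial\db\varphi$, and for all lifts $v$
$$N_\eta(\mu)=\int|A_\mu|^2\mu>0,\qquad
\int\tr{\db v}\mu=N_\eta(\mu)+q_\mu(v-v_\mu).$$
\end{lemma}

\begin{proof}
Take any extension, and let $v$ be the lift orthogonal to $F$ for the Levi
form. Then $\db v$ is symmetric (see \cite{Sch}). Adding $2\re(th)$ to
$\varphi$, for a function $h$ on $F$, changes $v$ by minus the
$(1,0)$-gradient of $h$. So it changes $\kappa(v)$ by $(1+\db^*\db)h$, with
the adjoint taken for $\mu$, and we can arrange $\kappa(v)=0$. Adding a term
$|t|^2h'$ we arrange $\varphi_{v\bar v}=0$. For this extension
$\int\sE(v_\mu+u)\mu=q_\mu(u)$. The formulae follow, since the left hand side
of (\ref{second}) does not depend on the lift.
\end{proof}

Here are some consequences. If $\mu\leq\mu'$ and $\mu'$ is regular, then
$$N_\eta(\mu)\leq\int|A_{\mu'}|^2\mu\leq N_\eta(\mu').$$
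Together with the semicontinuity, this shows that $N_\eta$ is continuous along
decreasing sequences, non-negative and monotone on $\sP$. The function
$\lambda_\eta$ is positive. It is continuous on $U$, being upper
semicontinuous and also a supremum over regular forms. Finally, for regular
$\mu$ and any extension with semi-positive Levi form along $F$, comparing
$v$ and $v_\mu$ in (\ref{second}) gives
\begin{equation}\label{lower}
N_\eta(\mu)\geq\int\bigl(\tr{\db v}-\sE(v)\bigr)\mu .
\end{equation}

For $\sigma\in H^0(F,2K)$ let $\tilde\sigma$ denote a holomorphic extension
in the direction $\eta$, and put
$L_v\tilde\sigma=v(\tilde\sigma)+2\sigma\,\partial_iv^i$. This is a smooth
section of $2K$ on $F$. Only the first order part of $\tilde\sigma$ matters.
By changing it we can add any holomorphic section to $L_v\tilde\sigma$.

\begin{proposition}\label{vertical}
Let $\mu\in\sP$, $\sigma\in H^0(F,2K)$ and
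$\mu_s=(\mu^2+s|\sigma|^2)^{1/2}$, for $s\geq0$.
\begin{enumerate}
\item[a)] If $\mu$ is regular, then for an absolute constant $c>0$
$$2\frac{d}{ds}N_\eta(\mu_s)\geq\frac{|Y(\sigma)|^2}{N_\xi(\mu_s)}
+c\,\min_{\tilde\sigma}\int\frac{|L_{v_{\mu_s}}\tilde\sigma|^2}{\mu_s}.$$
\item[b)] In general
$2N_\xi(\mu_s)\bigl(N_\eta(\mu_s)-N_\eta(\mu)\bigr)\geq s\,|Y(\sigma)|^2$,
and $2(\|\mu_s\|-\|\mu\|)\leq s\int|\sigma|^2/\mu$.
\end{enumerate}
\end{proposition}

\begin{proof}
In a) we may assume $s=0$. We use the K\"ahler form $i\partial\db\varphi$,
the metric $e^{-\varphi}$ on $K$, and the $(1,0)$-part $D'$ of its
connection. Write $A=A_\mu$. Then $A\sigma$ is a primitive $K$-valued
$(1,1)$-form. Since $v_\mu$ is a minimizer, the left hand side in a) is
$\int|A|^2|\sigma|^2/\mu$, the squared norm of $A\sigma$.

The corresponding tensor for $\xi$ is a primitive $\db$-closed $(1,1)$-form
with values in $-K$. Let $\beta$ be its conjugate, multiplied by $e^\varphi$.
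Then $D'\beta=0$, the squared norm of $\beta$ is $N_\xi(\mu)$, and
$(A\sigma,\beta)=-Y(\sigma)$. If $R$ is the component of $A\sigma$ orthogonal
to $\beta$, the left hand side in a) is therefore
$|Y(\sigma)|^2/N_\xi(\mu)+(R,R)$.

From $\db\kappa(v_\mu)=0$ one gets
$\partial_iA^i_{\bar k}=-A^i_{\bar k}\varphi_i$. Hence both
$\db L_{v_\mu}\tilde\sigma$ and $\pm D'(A\sigma)=\pm D'R$ have the
coefficients $A^i_{\bar k}(\sigma_i-2\varphi_i\sigma)$. For a $\db$-closed
$K$-valued $(2,1)$-form $\psi$, the Bochner--Kodaira--Nakano identity bounds
the norm of $D'^*\psi$ by that of $\db^*\psi$. Thus
$$|(D'R,\psi)|^2\leq(R,R)\,(\db^*\psi,\db^*\psi).$$
So the equation $\db g=\db L_{v_\mu}\tilde\sigma$ has a solution with
$c\int|g|^2/\mu\leq(R,R)$. This $g$ is $L_{v_\mu}\tilde\sigma$ for another
extension, which proves a).

Integrating a), and using that $N_\xi$ is monotone, we get the first part of
b) for regular $\mu$. The general case follows by decreasing approximation.
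The second part holds pointwise.
\end{proof}

For $0\neq s\in H^0(F,\nu K)$ let $F'$ be an equivariant desingularization of
the cyclic covering defined by $s$, and let $\omega=s^{1/\nu}$ be the
tautological $2$-form on $F'$. Integrals over $F'$ are divided by $\nu$.
Since $\omega$ is a section of the pullback of $K$, the form $A\omega$ is
smooth and $\db$-closed on $F'$. Let $e_\eta\in H^{1,1}(F')$ be its class.

\begin{lemma}\label{hodge}\
\begin{enumerate}
\item[a)] $N_\eta(|s|^{2/\nu})=-\int e_\eta\wedge\bar e_\eta$.
\item[b)] For $0\neq\sigma\in H^0(F,2K)$ and every lift $v$,
$$\int\tr{\db v}|\sigma|=N_\eta(|\sigma|)
+\frac14\min_{\tilde\sigma}\int\frac{|L_v\tilde\sigma|^2}{|\sigma|}.$$
\end{enumerate}
\end{lemma}

\begin{proof}
Write $A\omega=h+\db a$, with $h$ harmonic and $a$ in the same eigenspace as
$\omega$. By (\ref{wedge}) and Stokes' theorem
$$\int\tr A\,|s|^{2/\nu}=-\int h\wedge\bar h
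+\int\partial a\wedge\overline{\partial a}.$$
Replacing $v$ by $v+u$ replaces $a$ by $a+\iota_u\omega$. Let $u$ run through
the fields supported in the open set where the covering is \'etale. An $L^2$
form in our eigenspace which is orthogonal to all $\partial\iota_u\omega$ is
holomorphic over that set, hence on $F'$. Since $\partial a$ is orthogonal to
the holomorphic forms, the last integral can be made arbitrarily small. This
proves a).

For $\nu=2$ the $L^2$ section $2\omega\,\partial a$ of $2K$ has the same
$\db$ as $L_v\tilde\sigma$, off the divisor of $\sigma$. So it equals
$L_v\tilde\sigma$ for some extension, and the same orthogonality shows that
this extension is minimizing.
\end{proof}

\section{Extremal bicanonical forms}

We keep $F$ fixed and write $\lambda=\lambda_\eta$. For curves, the
Teichm\"uller norm is also the least supremum of a Beltrami differential.
The next lemma is the analogue. As $\tr A$ is not convex in $A$, we need
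\emph{random} lifts, i.e.\ finite sets of lifts with probabilities. $\E$
denotes the expectation, and ``in mean square'' refers to the expectation of
the squared $L^2$ norm.

\begin{lemma}\label{dual}
There are random lifts $v_j$ with
$$d_j=\lambda^2+1/j-\E\tr{\db v_j}\geq0$$
everywhere on $F$. The $v_j$ and their local divergences $\partial_iv_j^i$
are bounded in mean square, and $d_j\to0$ in $L^1$.
\end{lemma}

\begin{proof}
If $v_j$ does not exist, the Hahn--Banach theorem gives a probability measure
$\mu$ with $\int\tr{\db v}\mu\geq\lambda^2+1/j$ for all lifts. To get a
contradiction it suffices to show that $\mu\in\sP$. Replacing $v$ by $v+Ru$,
with $R\to\infty$, we see that $\int\tr{\db u}\mu\geq0$ for all $u$.

In a chart of the non-singular locus this property survives convolution and,
by (\ref{parts}), addition of a positive multiple of Lebesgue measure. If a
smooth density $e^\varphi$ has the property, apply it to
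$$u=R^{-1}e^{-\varphi}(\partial_2h\,\partial_1-\partial_1h\,\partial_2),
\qquad h=\chi e^{iR\,\re\ell},$$
with $\ell$ linear and $\chi$ a cut-off function. Here $\dv_\mu u=0$, and for
$R\to\infty$ the inequality $q_\mu(u)\geq0$ says that $\varphi$ is
plurisubharmonic. So the convolutions of $\mu$ have plurisubharmonic
logarithms. Hence $\mu$ is a plurisubharmonic function and is their
decreasing limit. It follows that $\mu$ is the sum of an element of
$\sP\cup\{0\}$ and of point masses at the singularities. The latter are
excluded by the $SU(2)$-invariant fields
$u=\chi(|z|/\eps)(\bar z^2\partial_1-\bar z^1\partial_2)$, for which
$\tr{\db u}$ is bounded independently of $\eps$ and equals $-2$ at the origin.

Now fix a regular $\mu_0$. By \ref{regular} the numbers
$\E q_{\mu_0}(v_j-v_{\mu_0})$ are bounded, which gives the mean square bounds.
For $\mu$ extremal and $\mu'=(\mu^2+s^2\mu_0^2)^{1/2}$, monotonicity gives
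$$s\int d_j\mu_0\leq\int d_j\mu'\leq(\lambda^2+1/j)\|\mu'\|-\lambda^2\|\mu\| .$$
Since $\|\mu'\|-\|\mu\|=o(s)$, we find $\int d_j\mu_0\to0$.
\end{proof}

We fix such a sequence. Let $\Sigma_\eta$ be the set of $\sigma\in H^0(F,2K)$
which have random extensions $\tilde\sigma_j$ with
$L_{v_j}\tilde\sigma_j\to0$ in mean square. It is a vector space.

\begin{proposition}\label{sigma}\
\begin{enumerate}
\item[a)] A section $\sigma\neq0$ lies in $\Sigma_\eta$ if and only if
$|\sigma|$ is extremal.
\item[b)] If $\mu$ is extremal and $\sigma\in\Sigma_\eta$, then
$\max(\mu,|\sigma|)$ is extremal.
\item[c)] If $\mu$ is extremal and $\lambda^2N_\xi(\mu)\leq W(\mu)$, then
$\tau_\mu\in\Sigma_\eta$.
\end{enumerate}
\end{proposition}

\begin{proof}
Write $\Psi(\mu)=\lambda^2\|\mu\|-N_\eta(\mu)\geq0$. For regular $\mu'$,
\ref{regular} and \ref{dual} give
\begin{equation}\label{deficit}
\limsup_j\ \E\,q_{\mu'}(v_j-v_{\mu'})\leq\Psi(\mu').
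\end{equation}

b) Let $\mu'\geq\mu$ be regular, extended as in \ref{regular}. For $p$ even,
put $\mu''=(\mu'^p+|\tilde\sigma_j|^p)^{1/p}$ and
$\vartheta=(|\sigma|/\mu'')^p$. With
$\kappa_\sigma=L_{v_j}\tilde\sigma_j/2\sigma$ one has, for the lift $v=v_j$,
$$\kappa''=(1-\vartheta)\kappa'+\vartheta\kappa_\sigma,\qquad
\varphi''_{v\bar v}=(1-\vartheta)\varphi'_{v\bar v}
+p\,\vartheta(1-\vartheta)|\kappa'-\kappa_\sigma|^2 .$$
Hence $\sE''\mu''\leq C_p(\sE'\mu'+|L_{v_j}\tilde\sigma_j|^2/\mu')$. Take the
expectation of (\ref{lower}) for $\mu''$, and let $j\to\infty$. As $d_j\to0$,
we get $\Psi(\mu'')\leq C_p\Psi(\mu')$. Now let $\mu'$ decrease to $\mu$, and
then let $p\to\infty$.

a) If $|\sigma|$ is extremal, then $\sigma\in\Sigma_\eta$ by \ref{hodge}, b).
For the converse apply b) to $\eps\mu$, and let $\eps\to0$.

c) Write $\tau=\tau_\mu$ and $W=W(\mu)$. We may assume $W>0$. Given $\eps>0$,
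choose $s_0>0$ small and then a regular $\mu'\geq\mu$ close to $\mu$, such
that $\mu'_s=(\mu'^2+s|\tau|^2)^{1/2}$ satisfies
$$W^2/N_\xi(\mu'_{s_0})\geq\lambda^2W-\eps\qquad\mbox{and}\qquad
\Psi(\mu')\leq\eps s_0 .$$
Let $m(s)$ be the minimum in \ref{vertical}, a). Since
$2\frac d{ds}\|\mu'_s\|\leq W$, we have
$2\frac d{ds}\Psi(\mu'_s)\leq\eps-c\,m(s)$ on $[0,s_0]$. So there is some
$s\in[s_0/2,s_0]$ with $c\,m(s)\leq6\eps$ and $\Psi(\mu'_s)\leq2\eps s_0$.

Let $\varphi$ be the weight of $\mu'_s$. For a vector field $u$ on $F$,
$$L_u\tau=\bigl(u(\tau)-2u(\varphi)\tau\bigr)+2\tau\,\dv_{\mu'_s}u .$$
The formula for the Levi form used in b), with $p=2$, shows that
$s\,|u(\tau)-2u(\varphi)\tau|^2\leq2\varphi_{u\bar u}\,\mu_s'^2$. Moreover
$s|\tau|^2\leq\mu_s'^2$. Therefore
$$\int|L_u\tau|^2/\mu'_s\leq\frac8s\,q_{\mu'_s}(u).$$
For $u=v_j-v_{\mu'_s}$ the expectation of the right hand side is at most
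$32\eps+o(1)$, by (\ref{deficit}). So
$\limsup\E\int|L_{v_j}\tilde\tau|^2/\mu'_s=O(\eps)$, for the extension
realizing $m(s)$. Since $\mu'_s$ is bounded independently of $\eps$, we obtain
$\tau\in\Sigma_\eta$.
\end{proof}

By a), $\Sigma_\eta$ does not depend on the sequence. As $F$ varies, these
spaces form a closed subset of the bundle of bicanonical forms. In particular
$\dim\Sigma_\eta$ is upper semicontinuous on $U$.

\begin{proposition}\label{pencil}
If $\dim\Sigma_\eta\geq2$, then $F$ is a product-quotient.
\end{proposition}

\begin{proof}
Let $\sigma_1,\sigma_2\in\Sigma_\eta$ be independent, and
$g=\sigma_2/\sigma_1$. Choose a non-singular model on which $g$ is a morphism,
take the Stein factorization, and restrict to a small disc around a general
point of its base. Then $g$ is a coordinate on the disc, and the fibres $C_g$
are non-singular of genus $\geq2$. The zero set $D$ of $\sigma_1$ is a
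non-empty union of disjoint sections, and its complement is an open subset of
$F$. We will show that the $C_g$ are isomorphic, for one such disc.

Off $D$ there are local coordinates $(g,\zeta)$ with
$\sigma_1=(dg\wedge d\zeta)^2$. Here $\zeta$ is unique up to the sign and up
to adding a holomorphic function of $g$. Near a component of $D$ we take the
function $\zeta$, possibly two-valued, which vanishes on it. It is a rational
power of a local equation of $D$.

Let $\tilde\sigma_{1j}$ and $\tilde\sigma_{2j}$ be the minimizing extensions
for $v_j$ in \ref{hodge}, b). Then $f_{ij}=L_{v_j}\tilde\sigma_{ij}$ satisfies
$\E\int|f_{ij}|^2/|\sigma_i|\to0$, and the extensions are bounded in mean
square by \ref{dual}. Fix a holomorphic lift $h$ in a chart of $F$, and put
$$\kappa_i=\frac{L_h\tilde\sigma_{ij}}{2\sigma_i},\qquad
\dot g=2g(\kappa_2-\kappa_1),\qquad
\dot\zeta=\int_0^\zeta(\kappa_1-\partial_g\dot g)\,d\zeta .$$
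The function $|\partial\sigma_i|^2/|\sigma_i|$ is locally integrable, being
bounded by a multiple of the Laplacian of $|\sigma_i|$. So the meromorphic
functions $\kappa_i$ are square integrable for $|\sigma_1|$. Hence there is
some $\eps>0$ such that, near $D$,
$$\kappa_i,\ \dot g=O(|\zeta|^{\eps-1})\qquad\mbox{and}\qquad
\dot\zeta=O(|\zeta|^\eps).$$
The constants are bounded in mean square, as the extensions vary in a finite
dimensional affine space. The holomorphic lift
$h_j=h-\dot g\,\partial_g-\dot\zeta\,\partial_\zeta$ annihilates both
$\tilde\sigma_{ij}$, and it depends affinely on them. Write
$$v_j=h_j+\gamma_j\partial_g+p_j\partial_\zeta .$$
Locally off $D$, the functions $p_j$ are bounded in mean square, and
\begin{equation}\label{small}
\gamma_j=g\Bigl(\frac{f_{2j}}{\sigma_2}-\frac{f_{1j}}{\sigma_1}\Bigr)
\qquad\mbox{and}\qquad
\partial_g\gamma_j+\partial_\zeta p_j=\frac{f_{1j}}{2\sigma_1}
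\end{equation}
tend to zero in mean square. Along a subsequence, $\E h_j$ converges to a
holomorphic lift $h_\infty$, and $\E v_j$ converges weakly in $L^2(F)$ to
$$v=h_\infty+p\,\partial_\zeta,\qquad\mbox{with }\ \partial_\zeta p=0.$$
So $p$ is antiholomorphic on almost every $C_g$.

\begin{claim}\label{vanish}
For almost all $g$ one has $p=O(|\zeta|)$ near $D$.
\end{claim}

To prove \ref{vanish}, let $M\geq|p|^2$ be a weak limit of $\E|p_j|^2$. It is
a measure on a punctured neighborhood of a component of $D$, with the
coordinates $(g,\zeta)$. This component is either a curve in the divisor of
$\sigma_1$ on $F$, or it lies over a base point of $g$. In both cases the
coefficient $s_1$ of $\sigma_1$ in the chart of $F$ vanishes along it.
Consequently
$$d\zeta=O(|\zeta|)\,dg+O(|\zeta|)\,d\log s_1,$$
and for small $\eps$ the Euclidean volume $|\sigma_1|/|s_1|$ of the chart
dominates $|\zeta|^{-\eps}|\sigma_1|$. For $u=v_j-h$ one has
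$p_j=u(\zeta)+\dot\zeta$ and
$$u(g)=\gamma_j-\dot g,\qquad
u(\log s_1)=f_{1j}/\sigma_1-2\kappa_1-2\partial_iu^i .$$
So, up to terms tending to zero locally off $D$, the function $p_j$ is
$O(|\zeta|^\eps)+O(|\zeta|)\,\partial_iu^i$. The bound for the divergences in
\ref{dual} yields
\begin{equation}\label{finite}
\int|\zeta|^{-2-\eps}\,dM<\infty .
\end{equation}

Next apply (\ref{parts}) to $v_j-h_j$ and to a test function $\rho\geq0$, in
the coordinates $(g,\zeta)$. By (\ref{small}) and \ref{dual}, the limit of the
expectations is the inequality
$\partial_\zeta\partial_{\bar\zeta}M\leq\lambda^2$. Let $m(r)$ be the mean of
$M$ over $|\zeta|=r$, averaged in $g$ against any test density. Then
$m(r)-\lambda^2r^2$ is a concave function of $\log r$. It is bounded below as
$r\to0$, hence non-increasing, and by (\ref{finite}) its limit at $r=0$ is
zero. So $m(r)\leq\lambda^2r^2$. As $\bar p$ is holomorphic in a root of
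$\zeta$, this proves \ref{vanish}.

\smallskip
The function $a=\partial p/\partial\bar\zeta$ does not depend on the chart.
It is antiholomorphic on $C_g-D$ and bounded by \ref{vanish}, hence equal to a
constant $a(g)$. For a path $\gamma$ in $C_g-D$ with end points on $D$, let
$\Pi_\gamma(g)=\int_\gamma d\zeta$. On the overlap of two charts $p$ jumps by
a holomorphic function of $g$, and $p$ vanishes at the end points.
Integrating $dp=a\,d\bar\zeta$ along $\gamma$, we see that
$a(g)\overline{\Pi_\gamma(g)}$ agrees almost everywhere with a holomorphic
function of $g$.

Suppose that $a=0$ almost everywhere, for all the discs. Then $p=0$ near $D$,
and $p$ is a holomorphic function of $g$ in every chart. So $v$ is holomorphic
on a Zariski open subset of $F$. Being $L^2$, it is a holomorphic lift of
$\eta$, contrary to \ref{not}.

Hence, for some disc, $a\neq0$ on a set of positive measure. Then the ratios
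$\Pi_\gamma/\Pi_{\gamma'}$ are both holomorphic and antiholomorphic, so they
are constant. The periods are local coordinates on a stratum of quadratic
differentials \cite{Ve}. Thus the pair $(C_g,d\zeta^2)$ is independent of $g$
up to scaling, and the fibration is isotrivial.
\end{proof}

\section{Cyclic coverings and the maximum principle}

Let $V_\nu\to U$ be the vector bundle with fibres $H^0(F,\nu K)$. Over a
Zariski open dense cone $V_\nu^0$ the coverings $F'$ form a smooth family.
Shrinking $U$, we assume that $V_2^0\to U$ is surjective. Let $\nabla$ be the
Chern connection and $\theta$ the Higgs field on the Hodge bundles $H^{p,q}$
of the primitive second cohomology. By Griffiths' curvature formula \cite{G},
a holomorphic section $e$ and a tangent vector $z$ satisfy
\begin{equation}\label{curv}
\partial_z\partial_{\bar z}|e|^2=|\nabla_ze|^2+|\theta_z^*e|^2-|\theta_ze|^2 .
\end{equation}

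Write $\mu=|s|^{2/\nu}$. The form $\omega$ is a holomorphic section of
$H^{2,0}$, with $|\omega|^2=\|\mu\|$. It is a section of the pullback of $K$,
and the Kodaira--Spencer class of $F'$ maps to the pullback of that of $F$. So
$\theta_z\omega=e_\eta$ for every $z$ over $\eta$, and $\theta_z$ kills
$\omega$ and $e_\eta$ if $z$ is vertical. For the same reason
$\theta_\xi e_\eta$ is well defined. Its product with a holomorphic $2$-form
$w$ in the conjugate eigenspace is $\pm Y(\omega w)$. The sections $\omega w$
are exactly the bicanonical forms with $\int|\sigma|^2/\mu<\infty$. With
\ref{hodge} this gives
\begin{equation}\label{dict}
|e_\eta|^2=N_\eta(\mu),\qquad|e_\xi|^2=N_\xi(\mu),\qquad
|\theta_\xi e_\eta|^2=W(\mu).
\end{equation}
Similarly $|\theta_\xi e_\xi|^2\leq C_0\|\mu\|$, with $C_0$ locally bounded on
$U$ and independent of $\nu$. All this holds over any base on which the
coverings form a smooth family.

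For a vertical vector $z=\dot s$ on $V_\nu^0$ one has
$\nabla_z\omega=(\dot s/\nu s)\,\omega$. Every holomorphic $2$-form $w$ in the
eigenspace of $\omega$ is obtained in this way, from
$\dot s=\nu w\omega^{\nu-1}$. In particular, $\xi$ and $\eta$ have lifts $z$
to $V^0_\nu$ with $\nabla_z\omega=0$. We call them \emph{horizontal}.

We will have to perturb $N_\eta$. Let $x_0\in U$, and let $dV$ be a smooth
positive volume form of mass one on the fibre over $x_0$. Cut $dV$ into pieces
$dV_\alpha$ supported in product charts of $\sX$, transport them to the nearby
fibres, and call their sum $dV$ again. If $\varphi_\alpha$ is the weight of
$\mu$ in the chart $\alpha$, put
$$\Theta(\mu)={\rm const}\cdot\exp\sum_\alpha\int\varphi_\alpha\,dV_\alpha ,$$
normalized by $\Theta(\mu)=\exp\int\log(\mu/dV)\,dV$ over $x_0$. The function
$\Theta$ is positive, continuous and homogeneous of degree one. Its logarithm
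is plurisubharmonic on each $V_\nu$, and on each fibre
$\Theta(\mu')/\Theta(\mu)=\exp\int\log(\mu'/\mu)\,dV$. For
$\delta_1,\delta_2\geq0$ consider, near $x_0$,
$$P=N_\eta+\delta_1N_\xi+\delta_2\Theta .$$

Suppose that $\mu$ has mass one and maximizes $P/\|\cdot\|$ on its fibre, and
that $W(\mu)>0$. Apply \ref{vertical}, b) to $\sigma=\tau_\mu$ and let
$s\to0$. One finds $N_\xi(\mu)>0$ and, with all functions evaluated at $\mu$,
\begin{equation}\label{fibremax}
\frac{W^2}{N_\xi}+\delta_2\Theta\int\frac{|\tau_\mu|^2}{\mu^2}\,dV\leq P\,W .
\end{equation}
In particular $W\leq PN_\xi$ at any such maximum. We now prove an inequality
in the other direction, at a maximum taken over the base as well.

\begin{lemma}\label{approx}
Let $\mu\in\sP$ lie over $x$, and let $P(\mu)>c\|\mu\|$. Then the same
inequality holds for some $|s|^{2/\nu}$, with $s\in V_\nu^0$ lying over a point
arbitrarily close to $x$.
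\end{lemma}

\begin{proof}
We may assume that $\mu$ is regular, and that $x=(0,0)$. Extend $\varphi$ as
in \ref{regular}, for $\xi$ and $\eta$ simultaneously, and add
$\eps(|b|^2+|t|^2)$. The result is strictly plurisubharmonic over a small
ball. For $\Lambda=\partial_t\partial_{\bar t}+\delta_1\partial_b\partial_{\bar b}$
and small $\eps$, (\ref{second}) gives
$\Lambda\|\mu\|<\delta_2\Theta(\mu)-c\|\mu\|$ at $x$.

Over a smaller ball, $\varphi$ is an $L^1$ limit of weights
$\frac1\nu\log|s|^2$, uniformly bounded above, for holomorphic sections $s$ of
$V_\nu$. Indeed, it is a limit of weights $\frac1m\max_i\log|s_i|^2$ (see
\cite{D}), and one takes for $s$ a general linear combination of high powers
of the $s_i$. After a small change, $s$ lies in $V_\nu^0$ off a proper
analytic subset. If the lemma failed, (\ref{curv}) would give, for
$\mu'=|s|^{2/\nu}$,
$$\Lambda\|\mu'\|\geq-N_\eta(\mu')-\delta_1N_\xi(\mu')
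\geq\delta_2\Theta(\mu')-c\|\mu'\|$$
off this subset. As $\|\mu'\|$ is continuous and its Levi form is bounded
below, the inequality between the outer terms holds on the ball, in the sense
of distributions. It passes to the limit, a contradiction.
\end{proof}

\begin{proposition}\label{horizontal}
Let $\delta_1>0$, and let $\psi$ be a smooth function on a small closed disc
$\Delta\subset U\cap(B_0\times\{t\})$. Assume that the maximum of
$e^{-\psi}P(\mu)/\|\mu\|$ over $\Delta$ is larger than its maximum over
$\partial\Delta$. Then it is attained at some $\mu$ of mass one with
$$P\,N_\xi\leq W+C_0\delta_1+P\,\psi_{b\bar b}.$$
\end{proposition}

\begin{proof}
Let $m$ be the maximum. By \ref{approx} and by semicontinuity, there are
sequences $\nu$ and $t'\to t$ for which the supremum over the part of
$V^0_\nu$ above $\Delta\times\{t'\}$ tends to $m$. For each of them, choose a
holomorphic function $R\not\equiv0$ on the part of $V_\nu$ above this disc,
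homogeneous of some degree $k$ and vanishing off $V_\nu^0$. For small $\eps>0$
the scale invariant function
\begin{equation}\label{test}
\log P-\log\|\mu\|-\psi+\eps\bigl(\log|R|^2-k\nu\log\|\mu\|\bigr)
\end{equation}
attains its maximum at a point of $V_\nu^0$ where $e^{-\psi}P/\|\mu\|$ is
close to $m$. This point lies over the interior of $\Delta$. Normalize it by
$\|\mu\|=1$, and let $z$ be the horizontal lift of $\xi$ there.

By (\ref{curv}) and (\ref{dict}),
$\partial_z\partial_{\bar z}\log\|\mu\|=-N_\xi$. Since $\log\Theta$ is
plurisubharmonic, (\ref{curv}) and the Cauchy--Schwarz inequality bound the
Laplacian of $\log P$, along a curve tangent to $z$, from below by a continuous
function with value $-(W+C_0\delta_1)/P$ at our point. The function
(\ref{test}) cannot be strictly subharmonic along this curve. So the asserted
inequality holds at this point.

A subsequence of these points converges to a maximizer $\mu$. Each summand of
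$P$ is upper semicontinuous and the sum converges to $P(\mu)$. Hence each
summand converges, and in particular $N_\xi$ does. As $W$ is upper
semicontinuous, the inequality holds for $\mu$.
\end{proof}

The next proposition is the place where we use that $f$ is smooth over a
product.

\begin{proposition}\label{constant}
The function $\lambda_\eta$ does not depend on $b$.
\end{proposition}

\begin{proof}
By continuity we may assume that $t$ is general. Then, near $t$, the family
has a compactification $\bar X\to B\times T$ which is smooth over $T$, and in
which the preimage of $S$ is a relative normal crossing divisor. Near this
divisor there are coordinates $(z^1,z^2,z^3,t)$ in which $b$ is a monomial in
the $z^i$. So $\eta$ has local holomorphic lifts annihilating $b$, everywhere
on $\bar X$. Glue them by a partition of unity to a smooth field $v$. The
restrictions of $\db v$ to the fibres are bounded for a hermitian metric on
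$\bar X$, so $\tr{\db v}\leq C$ on all fibres over $B_0$.

The proof of \ref{hodge} applies to the minimal models as well, and the norm
of $\theta_z\omega$ does not depend on the birational model of $F'$. Hence
$N_\eta(\mu)\leq C\|\mu\|$ on all $V_\nu^0$, and \ref{approx} gives
$\lambda_\eta^2\leq C$.

A subharmonic function which is bounded above on a quasi-projective curve is
constant. So it remains to show that $\log\lambda_\eta^2$ is subharmonic in
$b$. If not, there are a disc and a function $\psi$ with $\psi_{b\bar b}<0$,
such that $e^{-\psi}\lambda_\eta^2$ is larger at some interior point than on
the boundary. Then \ref{horizontal} applies for $\delta_2=0$ and small
$\delta_1$. With $W\leq PN_\xi$ it gives
$0\leq C_0\delta_1+P\psi_{b\bar b}$, which is false as $\delta_1\to0$.
\end{proof}

The next lemma is a variant of the negativity of kernels of Higgs fields used
in \cite{VZ1}.

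\begin{lemma}\label{yukawa}
$Y\neq0$ at a general point of $U$.
\end{lemma}

\begin{proof}
Assume that $Y\equiv0$, and fix a general $t$. After a finite base change the
family over $B_0\times\{t\}$ has a semi-stable model $g:X'\to B'$. The sheaves
$g_*\omega^m_{X'/B'}$ are ample for $m>1$ (see \cite{BV}, 1.3 and the lines
following it). Taking a high symmetric power, we find a section $s$ of some
$\omega_{X'/B'}^\nu$ which vanishes on one fibre, and whose divisor $D$ on a
general $F$ is non-singular and avoids the singular points.

Then $e_\eta$ is the image of the Kodaira--Spencer class under
$$H^1(F,T_F)=H^1(F,\Omega^1_F(-K))\longrightarrow H^1(F,\Omega^1_F(\log D)(-K)),$$
and the target is an eigenspace of $H^{1,1}(F')$ (see \cite{EV}, \S\,3). As
$H^0(D,-K|_D)=0$, we have $e_\eta\neq0$. Since $\theta_\xi e_\eta=0$, the
function $\log|e_\eta|^2$ is subharmonic off a finite subset of $B'$.

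By \ref{constant}, $|e_\eta|^2$ is bounded by a constant multiple of
$\int|s|^{2/\nu}$. By semi-stability this integral grows at most like
$(\log|b|)^2$, in a local coordinate $b$. So $\log|e_\eta|^2$ is subharmonic on
$B'$, hence constant. But it tends to $-\infty$ at the fibre where $s$
vanishes.
\end{proof}

We shrink $U$ once more, so that $Y$ vanishes nowhere. The last result of this
section rests on a local maximum property, in the spirit of \cite{Sl}.

\begin{proposition}\label{holom}
If $\dim\Sigma_\eta=1$ at all points of a disc in $U\cap(B_0\times\{t\})$,
then these lines form a holomorphic subbundle of $V_2$ over the disc.
\end{proposition}

\begin{proof}
The lines vary continuously. By \ref{constant} they are exactly the points of
${\mathbb P}(V_2)$ where $N_\eta(|\sigma|)/\|\sigma\|$ takes its maximal value
$\lambda^2$. Let $y=\ell/\ell_0$ be a local affine coordinate on
${\mathbb P}(V_2)$. It suffices to show that $\rho=\re(\alpha y+\beta)$
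satisfies the maximum principle along the graph of $\Sigma_\eta$, for all
holomorphic functions $\alpha(b)$ and $\beta(b)$. For then $y$ and $by$ are
harmonic along the graph, and $y$ is holomorphic.

First we note that each value $N_\eta(|\sigma|)$ is a limit of values at nearby
points of $V_2^0$. Fix $\sigma'\in V_2^0$ in the same fibre, and a lift $v$.
Let $g$ and $g'$ be the minimizing sections $L_v\tilde\sigma$ and
$L_v\tilde\sigma'$ in \ref{hodge}, b). For $a\in\C$,
$$N_\eta(|\sigma+a\sigma'|)\geq\int\tr{\db v}|\sigma+a\sigma'|
-\frac14\int\frac{|g+ag'|^2}{|\sigma+a\sigma'|}.$$
The mean of $1/|\sigma+a\sigma'|$ over $|a|<r$ is at most a constant divided by
$\max(|\sigma|,r|\sigma'|)$. So the mean of the right hand side tends to
$N_\eta(|\sigma|)$ as $r\to0$, by dominated convergence.

Now suppose that $\rho$ violates the maximum principle over some disc. For
large $k$, so does $H/\|\sigma\|$, where
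$H=|\ell_0(\sigma)|\,e^{k\rho+|b|^2}$. For small $\delta$, the maximum of
$(N_\eta+\delta H)/\|\sigma\|$ on a compact neighborhood of the graph exceeds
$\lambda^2$ and is attained only in the interior. Multiply $H$ by $|R|^\eps$,
where $R\not\equiv0$ is a holomorphic function on the affine chart which
vanishes off $V_2^0$. By the preceding paragraph, for small $\eps$ there is
still an interior maximum $c>\lambda^2$, and necessarily $R\neq0$ there.

At this point of $V_2^0$ the function $N_\eta-c\|\sigma\|+\delta H|R|^\eps$ has
a local maximum. The last term is plurisubharmonic, strictly so in the
directions over $\xi$. For the horizontal lift of $\xi$, (\ref{curv}) and
(\ref{dict}) therefore give
$$cN_\xi<W .$$
Let $z$ be the vertical vector with $\nabla_z\omega=w=\tau_{|\sigma|}/\omega$,
so that $|w|^2=W$. In this direction (\ref{curv}) gives
$|\nabla_ze_\eta|^2\leq cW$. If $z'$ is the horizontal lift of $\eta$, the
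identity $\nabla\theta=0$ shows that $\nabla_ze_\eta=\theta_{z'}w$. Hence
$$W=|Y(\omega w)|=\Bigl|\int\theta_{z'}w\wedge e_\xi\Bigr|
\leq(cW N_\xi)^{1/2},$$
a contradiction.
\end{proof}

\section{The proof of theorem \ref{main}}

Fix a point $x_0=(0,t)\in U$ and a small closed disc $\Delta$ around it in
$B_0\times\{t\}$. On $\Delta$ the function $\lambda=\lambda_\eta$ is constant.
We first produce extremal bicanonical forms. The term $\Theta$ serves as a
barrier: it prevents the maximizers from becoming so singular that
$\tau_\mu=0$.

\begin{claim}\label{barrier}
Given $dV$ and $\eps>0$, put $\Phi=\Theta+\eps N_\xi$. For large $k$, consider
$\Phi(\mu)-k\lambda^2|b|^2$ on the set of extremal forms of mass one over
$\Delta$. Its maximum is attained at some $\mu$ with
\begin{enumerate}
\item[a)] $\lambda^2N_\xi(\mu)\leq W(\mu)$,
\item[b)] $Y(\sigma)=\int\sigma\bar\tau_\mu/\mu$ for \emph{all}
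$\sigma\in H^0(F,2K)$,
\item[c)] $0\neq\tau_\mu\in\Sigma_\eta$.
\end{enumerate}
\end{claim}

\begin{proof}
Take $P=N_\eta+\delta\Phi$ and $\psi=\delta k|b|^2$. Since $\Phi$ is bounded on
the forms of mass one, \ref{horizontal} applies for large $k$ and all
$\delta>0$. Let $\mu_\delta$ be the maximizer it provides. Then
\begin{equation}\label{gap}
PN_\xi-W=O(\delta)\qquad\mbox{at }\mu_\delta .
\end{equation}
For any $\sigma$ put $\mu'=(\mu_\delta^2+s|\sigma|^2)^{1/2}$. Maximality and
monotonicity give
$$\delta\Theta\int\log(\mu'/\mu_\delta)\,dV\leq P\int(\mu'-\mu_\delta),$$
with $\Theta$ and $P$ evaluated at $\mu_\delta$. One has
$\mu'-\mu_\delta\leq\mu'\log(\mu'/\mu_\delta)$. So the set where
$2P\mu'\leq\delta\Theta\,dV$ contributes to the right hand side at most half of
the left hand side. The complement contributes $O(s)$. By Fatou's lemma
$\int|\sigma|^2\mu_\delta^{-2}dV<\infty$.

Therefore b) holds for $\mu_\delta$, and $W(\mu_\delta)>0$ because $Y\neq0$.
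Write $\tau_\delta=\tau_{\mu_\delta}$. By (\ref{fibremax}) and (\ref{gap}),
$$\delta\Theta\int\frac{|\tau_\delta|^2}{\mu_\delta^2}\,dV
\leq\frac W{N_\xi}\,(PN_\xi-W)\leq P\,(PN_\xi-W)=O(\delta).$$
Thus $\bar\tau_\delta/\mu_\delta$ is bounded in $L^2(dV)$, and $\tau_\delta$ is
bounded.

Let $\delta\to0$ along a sequence for which $\tau_\delta$ converges and
$\mu_\delta\to\mu$ almost everywhere. Then $\bar\tau_\delta/\mu_\delta$
converges in $L^1$, which gives b). For every extremal $\mu'$ of mass one, over
a point $b'$, we have
$$e^{-\delta k|b_\delta|^2}\bigl(N_\eta(\mu_\delta)+\delta\Phi(\mu_\delta)\bigr)
\geq e^{-\delta k|b'|^2}\bigl(\lambda^2+\delta\Phi(\mu')\bigr).$$
Hence $\mu$ is extremal. As $N_\eta(\mu_\delta)\leq\lambda^2$, we also get
$$\liminf\Phi(\mu_\delta)-k\lambda^2|b|^2\geq\Phi(\mu')-k\lambda^2|b'|^2 .$$
So $\mu$ is a maximizer. The choice $\mu'=\mu$ shows that
$N_\xi(\mu_\delta)\to N_\xi(\mu)$, and a) follows from (\ref{gap}). Finally c)
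follows from a), b) and \ref{sigma}, c).
\end{proof}

For $k\to\infty$ the base point of $\mu$ tends to $x_0$. By semicontinuity,
$\Sigma_\eta\neq0$ at every point of $U$.

\begin{claim}\label{line}
Assume that $\dim\Sigma_\eta=1$ at $x_0$, and let $r<1$. At points arbitrarily
close to $x_0$, the space $\Sigma_\eta$ is spanned by a section $\sigma$ with
$\|\sigma\|=1$ and
$$|Y(\sigma)|\geq r\|Y\|,\qquad r\lambda_\eta^2N_\xi(|\sigma|)\leq\|Y\|^2 .$$
\end{claim}

\begin{proof}
Let $\sigma_0$ span $\Sigma_\eta$ at $x_0$, with $\|\sigma_0\|=1$. A regular
approximation of $|\sigma_0|$ from above gives a form $dV$ with
$|\sigma_0|<(1+\eps)dV$ and $\Theta(|\sigma_0|)>1-\eps$. Take $\mu$ as in
\ref{barrier}, with $k$ large. On its fibre $\Sigma_\eta$ is spanned by a
section $\sigma$ of norm one, close to $\sigma_0$. So
$|\sigma|\leq(1+\eps)dV$. Moreover $\Phi(\mu)\geq\Phi(|\sigma_0|)>1-\eps$, and
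hence $\Theta(\mu)/\Phi(\mu)=1-O(\eps)$.

By \ref{sigma}, b), the form $\mu'=\max(\mu,r|\sigma|)$ is extremal, so that
$\Phi(\mu')\leq\Phi(\mu)\|\mu'\|$. It follows that
\begin{align*}
\Theta(\mu)\int\log(\mu'/\mu)\,dV&\leq\Phi(\mu)\int(\mu'-\mu)\\
&\leq r(1+\eps)\Phi(\mu)\int\log(\mu'/\mu)\,dV .
\end{align*}
For small $\eps$ this forces $\mu'=\mu$, i.e.\ $\mu\geq r|\sigma|$.

By \ref{barrier}, c), $\tau_\mu=c\sigma$ for some constant $c$. Now
\ref{barrier}, b) gives $\|Y\|\leq|c|/r$ and
$|Y(\sigma)|=|c|\int|\sigma|^2/\mu\geq|c|$. The second inequality follows from
$$r\lambda^2N_\xi(|\sigma|)\leq\lambda^2N_\xi(\mu)\leq W(\mu)\leq\|Y\|^2 .
\qedhere$$
\end{proof}

From now on assume that the general fibre is not a product-quotient. By
\ref{pencil}, both $\Sigma_\eta$ and $\Sigma_\xi$ are lines off a countable
union of curves in $U$.

The norm $\|\sigma\|$ is strictly convex. So in each fibre of $V_2$ there is
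exactly one line $\sL$ on which $|Y(\sigma)|=\|Y\|\,\|\sigma\|$, and it varies
continuously. The first inequality in \ref{line} shows that $\Sigma_\eta=\sL$
at very general points. The definition of $\sL$ is symmetric, so
$\Sigma_\xi=\sL$ there as well. By closedness,
$\sL\subset\Sigma_\xi\cap\Sigma_\eta$ on all of $U$. The second inequality in
\ref{line} now gives $\lambda_\xi\lambda_\eta\leq\|Y\|$. For
$0\neq\sigma\in\sL$ and $\omega=\sqrt\sigma$ we obtain
$$|e_\xi|\,|e_\eta|=\lambda_\xi\lambda_\eta\|\sigma\|\leq|Y(\sigma)|
=\Bigl|\int e_\xi\wedge e_\eta\Bigr|$$
and
$$|\theta_\xi e_\eta|\,|\omega|\leq\|Y\|\,\|\sigma\|=|Y(\sigma)|
=\Bigl|\int\theta_\xi e_\eta\wedge\omega\Bigr| .$$
Both are cases of equality in the Cauchy--Schwarz inequality. Hence
\begin{equation}\label{equal}
\C e_\xi=\C\bar e_\eta,\qquad\C\,\theta_\xi e_\eta=\C\bar\omega,\qquad
|\theta_\xi e_\eta|\,|\omega|=|e_\xi|\,|e_\eta|\neq0 .
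\end{equation}

For very general $t$, the points of $U\cap(B_0\times\{t\})$ with
$\dim\Sigma_\eta\geq2$ form a closed countable set. By \ref{holom}, $\sL$ is
holomorphic in $b$ off this set. Being continuous, it is holomorphic in $b$
everywhere, first for such $t$ and then for all $t$. The same holds for the
other variable. So $\sL$ is a holomorphic subbundle of $V_2$.

Let $\sigma$ be a local holomorphic generator of $\sL$. Off a proper analytic
subset the desingularized double coverings form a smooth family. The sections
$\omega$, $e_\xi$, $e_\eta$ and $\theta_\xi e_\eta$ are holomorphic. By
(\ref{equal}) the four lines they span are permuted by complex conjugation, so
each of them is stable under $\nabla$. The ratio
$|e_\eta|^2/|\omega|^2=\lambda_\eta^2$ does not depend on $b$. Therefore
(\ref{curv}) gives
$$\frac{|\theta_\xi^*e_\eta|^2-|\theta_\xi e_\eta|^2}{|e_\eta|^2}
=\partial_b\partial_{\bar b}\log|e_\eta|^2
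=\partial_b\partial_{\bar b}\log|\omega|^2=-\frac{|e_\xi|^2}{|\omega|^2}.$$
By (\ref{equal}) this means $\theta_\xi^*e_\eta=0$ or, after conjugation,
$\theta_\xi e_\xi=0$. In the same way $\theta_\eta e_\eta=0$. In particular
$e_\xi$ and $e_\eta$ are isotropic. As their product is non-zero, they are
independent.

So the span of $\omega$, $e_\xi$, $e_\eta$ and $\bar\omega$ has rank four, and
it is stable under $\nabla$, $\theta$ and conjugation. It is a real subvariation
of Hodge structures with Hodge numbers $(1,2,1)$. The two isotropic lines in its
$(1,1)$-part correspond to the two factors of the period domain. They are
spanned by $\theta_\xi\omega$ and $\theta_\eta\omega$, so the period map has the
form required in \ref{types}, b).

It remains to see that $\sL$ is algebraic. As $\C\omega$ is stable under
$\nabla$, the continuous function $-\log\|\sigma\|$ is plurisubharmonic. Fix a
general slice in either direction, and a rational section $\ell$ of the dual
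of $V_2$ over it. Then $\log(|\ell(\sigma)|/\|\sigma\|)$ is subharmonic off a
finite subset of the complete curve. At the points of this subset it has at
most logarithmic growth. Indeed, after semi-stable reduction a local basis of
the direct image of $\omega^2$ stays independent on the reduced central fibre,
so $\|\sigma\|$ dominates the coordinates of $\sigma$ in this basis, by Fatou's
lemma.

Consequently $\ell(\sigma)$ vanishes identically or has finitely many zeros. A
non-constant ratio $\ell(\sigma)/\ell_0(\sigma)$ thus takes each value finitely
often, and by Picard's theorem it is rational on the slice. A meromorphic
function on $U$ which is rational on the general slices in both directions is
rational, by Levi's extension theorem. So $\sL$ is algebraic, and \ref{main} is
proved. \qed

\begin{proof}[Proof of \ref{add}]
Apply the preceding argument to the products of general complete intersection
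curves in $Z_1$ and $Z_2$. For almost all $(b,t)$, and almost all
$\xi\in T_bZ_1$ and $\eta\in T_tZ_2$, it shows that
$\Sigma_\xi=\Sigma_\eta=\C\sigma$ and $e_\eta\in\C\bar e_\xi$.

Fix $b$, $t$ and $\xi$, and hence $\sigma$, such that this holds for almost all
$\eta$. The linear map $\eta\mapsto e_\eta$ then has rank one. For a regular
$\mu_0$ of mass one, the inequality $|e_\eta|^2\geq N_\eta(\mu_0)\|\sigma\|$
holds for almost all $\eta$. Both sides are hermitian forms, so it holds for all
$\eta$. By \ref{regular}, $e_\eta=0$ implies that the Kodaira--Spencer class of
$\eta$ vanishes. Thus $v_2=1$, and by symmetry $v_1=1$.

The kernel of the Kodaira--Spencer map is the null space of the seminorm
$\eta\mapsto\lambda_\eta$. By \ref{constant}, applied to curves through two
general points of $Z_1$, this seminorm does not depend on $b$.
\end{proof}

\section{Moduli schemes and finiteness}

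Fix a polynomial $h$ of degree two and a non-singular connected
quasi-projective variety $Z$. In this section a family over $Z$ is a smooth
projective family of surfaces with ample canonical sheaf and Hilbert polynomial
$h$, and $M_h$ denotes the moduli scheme.

We use (B) in the form proved in \cite{KL}, \S\S\,4 and 6: there are a scheme
$H$ of finite type and a family over $Z\times H$, such that each family over $Z$
is isomorphic to one of its slices $Z\times\{t\}$. Moreover, a given morphism
$Z\to M_h$ is induced by only finitely many families. Indeed, fix one of them,
and an open dense subset of $Z$ over which its automorphism group scheme is
finite and \'etale. Any other one defines a torsor over this subset and is
determined by it, and there are finitely many such torsors.

\begin{corollary}\label{fin1}
Up to isomorphism, $Z$ carries only finitely many families of variation at least
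two whose general fibre is not a product-quotient.
\end{corollary}

\begin{corollary}\label{fin2}
There are finitely many curves $T_1,\ldots,T_r$, with $r\geq0$, and families of
K3 type over $B_0\times T_i$, with the following property. Consider the
non-isotrivial families over $B_0$ whose general fibre is not a
product-quotient. All but finitely many of them induce the same morphism
$B_0\to M_h$ as a slice $B_0\times\{t\}$ of one of these $r$ families.
\end{corollary}

\begin{proof}[Proof of \ref{fin1} and \ref{fin2}]
For \ref{fin2} put $Z=B_0$. By noetherian induction it suffices to treat the
families parameterized by a small Zariski open subset of an irreducible
subvariety $H'\subset H$ in which the families under consideration are dense.
The general fibre over $Z\times H'$ is then not a product-quotient. If the
morphism $Z\to M_h$ does not depend on the point of $H'$, only finitely many
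families occur.

Otherwise \ref{add} applies to $Z\times H'$. For \ref{fin1} this is impossible,
since $v_1\geq2$. For \ref{fin2}, the Kodaira--Spencer map on $T_tH'$ has rank
one and its kernel is independent of $b$. So the morphisms $B_0\to M_h$
parameterized by $H'$ form a curve in the scheme of morphisms. A general curve
$T\subset H'$ contains parameters for all but finitely many of them, and the
family over $B_0\times T$ is of K3 type by \ref{main}.
\end{proof}

A surface $F$ with ample cotangent sheaf is not a product-quotient. It contains
no rational curves, so a dominant rational map from $C\times C'$ would be a
morphism, and the pullback of $T_F$ to $C$ would have a non-zero section. Hence
Shafarevich's finiteness statement holds without exceptions for families of
such surfaces of variation at least two.

\end{document}
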